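\documentclass[a4paper,10pt]{amsart}
\usepackage{a4wide,amssymb,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\LL}{\mathcal L}
\newcommand{\CC}{\mathcal C}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Span}{span}
\DeclareMathOperator{\pr}{pr}

\title[Entropy solutions of the pressureless Euler system]{Global entropy solutions of the three-dimensional pressureless Euler system for arbitrary data}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Pressureless Euler system, sticky particles, entropy inequalities, Nikodym sets, optimal transport duality}

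\begin{document}
\begin{abstract}
We prove that in dimension $d\le3$ the pressureless Euler system has a global entropy solution for every finite mass distribution and every square integrable initial velocity. The solution has a single velocity at each point, carries no defect measure, and satisfies the entropy inequality for every convex Lipschitz function of the velocity.

The proof prescribes the collisions directly. Deflected mass is sent into a null set of Nikodym type, where it overlaps with nothing. When there can be no first collision, we build infinite collision trees backwards in time. Three is the largest dimension in which their mass ratios suffice to steer the particles into each other.
\end{abstract}
\maketitle

\section{Introduction}
A cloud of dust whose grains interact only through inelastic collisions is described by the pressureless Euler system
\begin{equation}\label{eq:euler}
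\partial_t\rho+\Div(\rho v)=0,\qquad \partial_t(\rho v)+\Div(\rho v\otimes v)=0\qquad\text{in }(0,\infty)\times\R^d.
\end{equation}
The model goes back to \textsc{Zeldovich}'s theory of galaxy formation \cite{Z}, where $d=3$. Trajectories can cross in finite time even for smooth data, and afterwards $\rho$ must be sought among measures. An inelastic collision replaces velocities by averages. This leads to the entropy inequalities of \textsc{Bouchut} \cite{Bo},
\begin{equation}\label{eq:entropy}
\partial_t\big(\rho S(v)\big)+\Div\big(\rho vS(v)\big)\le0\qquad\text{for convex }S:\R^d\to\R .
\end{equation}

For $d=1$ the Cauchy problem is well understood. Global solutions were constructed by \textsc{Grenier} \cite{G}, \textsc{E, Rykov \& Sinai} \cite{ERS} and \textsc{Brenier \& Grenier} \cite{BG}. \textsc{Natile \& Savar\'e} \cite{NS} treated all data with finite quadratic moments, representing the solution by a projection onto the cone of nondecreasing maps. Uniqueness under Oleinik's condition and an initial energy condition is due to \textsc{Huang \& Wang} \cite{HW}; see also \textsc{Hynd \& Kim} \cite{HK}.

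For $d\ge2$ existence for general data has remained open (see the introduction of \cite{HK}). \textsc{Sever} \cite{S} proposed a construction of solutions in which all particles that meet stay together, but \textsc{Bressan \& Nguyen} \cite{BN} showed that such solutions need not exist. \textsc{Cavalletti, Sedjro \& Westdickenberg} \cite{CSW} obtained measure-valued solutions, which may carry a residual stress; see \cite{GRSW} for weak--strong uniqueness in a class of this kind. The work closest to ours is that of \textsc{Bianchini \& Daneri} \cite{BD}. They introduced a compact class of dissipative evolutions, in which several velocities may coexist at a point, and proved that for a comeager set of data the only such evolution is a collisionless free flow. Other constructions concern special data, for instance analytic singular curves \cite{BCH} or radial flows \cite{CHT}, or use convex integration and do not provide \eqref{eq:entropy} \cite{CFGS}.

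Here we solve \eqref{eq:euler}--\eqref{eq:entropy} globally for all data of finite mass and energy in dimension $d\le3$ (Theorem \ref{thm:main}).

The inequalities \eqref{eq:entropy} are linear in the phase space distribution and survive weak limits. What is lost in a limit is the uniqueness of the velocity: two streams that narrowly miss each other in every approximation may end up occupying the same region. We call this \emph{overlap}. On the line it is controlled by the ordering of the particles, which underlies the cone of \cite{NS}. Having no substitute for this ordering, we prescribe the collisions ourselves. There are three main points.

First, one collision suffices to remove a particle from all later overlap, because its outgoing line can be placed in a null set of Nikodym type. Together with a matching argument, this allows us to glue solutions for different portions of the mass. It is then enough to find a solution for \emph{some} nonzero portion of it.

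Second, it may happen that every portion of the mass overlaps with itself immediately after a critical time. Caustics and rough initial velocities both produce this situation. A particle must then be deflected by particles that have already been deflected, so there is no first collision. We construct infinite collision trees backwards in time. Two moving particles in $\R^3$ meet under two conditions, and the two preceding collisions supply exactly two parameters, their mass ratios. We show that these equations can always be solved with ratios in $(0,1)$, unless the trees can be kept in a subspace of lower dimension.

Third, in dimension three no parameter is left to place the trajectories in a null set. We use the choice of the collision partners instead. In trees of nearly maximal Shannon entropy, a trajectory carries almost no information about any one ancestor. A random selection then confines the trajectories to a small set while preserving the initial mass.

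Several tools are borrowed. We use \textsc{Falconer}'s version \cite{F} of Nikodym's set (see also \cite{CCHK}), the transport duality of \textsc{Kellerer} \cite{K} in the form of \cite{BLS}, and \textsc{Ekeland}'s principle \cite{E}. The random selection is the soft covering argument of \textsc{Wyner} \cite{W} and \textsc{Han \& Verd\'u} \cite{HV}. Lemma \ref{le:thin} is an elementary case of an observation of \textsc{Alberti} \cite{A}. Lemma \ref{le:tangent} is in the spirit of \cite{AM}, and the saturation of entropy in that of \cite{H}.

\subsection*{Plan of the paper}
Section \ref{sec:main} states the results and Section \ref{sec:tools} collects four measure theoretic lemmas. In Section \ref{sec:glue} the problem is reduced to a local statement, Theorem \ref{thm:cascade}. Section \ref{sec:trees} proves that statement whenever a suitable family of elementary collisions exists, and Section \ref{sec:geometry} constructs such a family. The proofs of the main results are completed in Section \ref{sec:end}.

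\section{Main results}\label{sec:main}
\subsection*{Entropy solutions}
\begin{theorem}[Global existence]\label{thm:main}
Let $d\le3$, let $\rho_0$ be a finite nonnegative Borel measure on $\R^d$, and let $v_0\in L^2(\rho_0;\R^d)$. There exist a narrowly continuous curve of measures $(\rho_t)_{t\ge0}$ starting from $\rho_0$ and a Borel field $v$ with the following properties.
\begin{enumerate}[(a)]
\item The energy $\int|v_t|^2\dd\rho_t$ is essentially nonincreasing and at most $\int|v_0|^2\dd\rho_0$.
\item For every convex Lipschitz $S$ and every nonnegative $\varphi\in C^1_c([0,\infty)\times\R^d)$,
\[
\int_0^\infty\!\!\int S(v)\big(\partial_t\varphi+v\cdot\nabla\varphi\big)\dd\rho_t\dd t+\int S(v_0)\varphi(0,\cdot)\dd\rho_0\ge0 .
\]
\end{enumerate}
\end{theorem}
Taking $S$ affine shows that $(\rho,v)$ is a distributional solution of \eqref{eq:euler} with data $(\rho_0,v_0)$. Taking for $S$ the distance to a convex set shows that $v$ stays in the closed convex hull of the range of $v_0$. In particular, if $v_0$ is bounded then (b) holds for all convex $S$.

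\subsection*{Flows in the space of lines}
A \emph{line} is a point $p=(x_p,v_p)$ of $\LL:=\R^3\times\R^3$. We write $p(t):=x_p+tv_p$ and also regard $p$ as a straight line in space-time $\R^4$.

Let $\nu$ be a finite measure on $\LL$ with finite energy $\int|v_p|^2\dd\nu$. A \emph{flow} issuing from $\nu$ is a Borel family $(f_t)_{0<t<1}$ of measures on $\LL$ with the same mass as $\nu$, whose energy is essentially nonincreasing and at most that of $\nu$, and such that
\begin{equation}\label{eq:flow}
\int_0^1\!\!\int S(v_p)\frac{\mathrm d}{\mathrm dt}\varphi(t,p(t))\dd f_t\dd t+\int S(v_p)\varphi(0,p(0))\dd\nu\ge0
\end{equation}
for all convex Lipschitz $S$ and all $0\le\varphi\in C^1_c([0,1)\times\R^3)$. By Jensen's inequality, finitely many particles that move freely and average their velocities at collisions form a flow. Flows can be superposed, and a weak limit of flows with uniformly bounded supports is a flow. A measure on $\LL$ is \emph{monokinetic at time $t$} if $p\mapsto p(t)$ is injective on a set of full measure.

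Fix $\omega_1,\dots,\omega_5\in\R^3$, any three of them independent, and put $\pr_j(t,x):=(t,\omega_j\cdot x)$. Borel sets $N_1,\dots,N_5\subset\R^2$ define the set
\[
Z=\{z\in\R^4:\ \pr_jz\in N_j\text{ for at least three indices }j\}.
\]
We call $Z$ \emph{thin} if the $N_j$ are Lebesgue null, and \emph{$\eps$-thin} if they are open with area less than $\eps$. A countable union of thin sets lies in a thin set, and so does the upper limit of a sequence of $2^{-n}$-thin sets. A family $(f_t)$ is \emph{thin} if $f_t\dd t\ll\dd t\otimes\nu'$ for some finite measure $\nu'$, and there is a thin set containing $(t,p(t))$ for $f_t\dd t$-a.e.\ $(t,p)$.

\begin{theorem}[Structure of the solution]\label{thm:flow}
From every finite measure $\mu$ on $\LL$ with finite energy there issues a flow $f$ such that $f_t$ is monokinetic at time $t$ for a.e.\ $t$. Moreover $f=f^r+f^s$, where $f^r_t\le\mu$ and $f^s$ is thin.
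\end{theorem}
Thus part of the mass still follows the free motion of Zeldovich, and the rest is concentrated on a Lebesgue null set.

\begin{remark}
The solutions are not claimed to be unique. Their particles may cross at exceptional times and may share momentum without merging, and by \cite{BN} one cannot require complete stickiness. We make no claim for $d\ge4$.
\end{remark}

\subsection*{Conventions}
The mass of a measure $\nu$ is $|\nu|$. A set is \emph{positive} if it has positive measure. \emph{Nearly all} of a measure means all but an arbitrarily small mass. Measurable choices are made by von Neumann's selection theorem without further mention.

\section{Overlap, thin sets and matchings}\label{sec:tools}
A \emph{pencil} is an ordered pair $\pi=(p,q)$ of distinct lines that meet at a time $t\in[0,1]$. Its \emph{vertex} is $(t,p(t))$, its \emph{direction} is $w=v_q-v_p$, and its \emph{plane} is the plane of $\R^4$ containing $p$ and $q$. We put $\pi_\lambda:=(1-\lambda)p+\lambda q$.

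Let $\nu$ be a finite measure on $\LL$. Let $\Lambda_t$ be the coupling of $\nu$ with itself under which $p(t)=q(t)$ and $p,q$ are conditionally independent given this point, restricted to $\{p\neq q\}$. The \emph{overlap measure} $\Lambda:=\int_0^1\Lambda_t\dd t$ is a symmetric measure on pencils. Under it the law of $(t,p)$ is at most $\dd t\otimes\nu$. In particular, \emph{given one of the two lines, the time has an absolutely continuous law}. For densities $g_t\ge0$,
\begin{equation}\label{eq:mono}
g_t\nu\text{ is monokinetic at time $t$ for a.e.\ }t\iff g_t(p)g_t(q)=0\quad\Lambda\text{-a.e.}
\end{equation}
The same construction applies to lines that carry labels.

\begin{lemma}\label{le:thin}
The vertex of $\Lambda$-a.e.\ pencil lies outside any given thin set.
\end{lemma}
\begin{proof}
We have $\omega_j\cdot w\ne0$ for at least three $j$, and two triples among five indices intersect. So it suffices to fix $j$ and $a<b$, restrict $\Lambda$ to $\{\omega_j\cdot v_p<a,\ \omega_j\cdot v_q>b\}$, and show that the law $\varrho$ of $\pr_j(t,p(t))$ is absolutely continuous. It is dominated by each of the images $\varrho^-,\varrho^+$ of $\dd t\otimes\nu$ restricted to the lines of slope less than $a$ and greater than $b$, respectively. Two planar lines of slopes $a'\ne b'$, carrying the measure $\dd t$ and mollified, have $L^2$ product $1/|a'-b'|$. Hence the mollifications satisfy $\int\varrho_\eps^2\le\int\varrho^-_\eps\varrho^+_\eps\le|\nu|^2/(b-a)$.
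\end{proof}

\begin{lemma}\label{le:nikodym}
For every finite measure on pencils there is a thin set $Z$ such that, for a.e.\ $\pi$, the part of $\pi_\lambda$ after the vertex lies in $Z$ for a residual set of $\lambda\in\R$.
\end{lemma}
\begin{proof}
There is a null set in $\R^2$ that contains a punctured line through every point \cite{F}, and we may take it to be a $G_\delta$. Let $J$ be an interval with rational endpoints. For a positive set of points the directions of these lines lie in a short arc. After a linear map we obtain a null set $M_J$ and a positive set $A_J$, each point of which has a punctured line in $M_J$ with slope in $J$.

By Fubini's theorem, countably many translates of $A_J$ cover the $j$-th projection of a.e.\ vertex. Let $N_j$ be a null $G_\delta$ containing the corresponding translates of $M_J$ for all $J$. For a.e.\ vertex, the slopes of the open forward rays contained in $N_j$ form a dense $G_\delta$. Finally, for at least three $j$ the slope of $\pr_j\pi_\lambda$ is a nonconstant affine function of $\lambda$.
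\end{proof}

\begin{lemma}[Matching]\label{le:match}
Let $\Theta$ be a finite measure on a Polish space and $R$ a Borel relation such that every positive compact set contains a pair in $R$. For every $\eps>0$ there is a measure on $R$ of mass at least $|\Theta|-\eps$ whose two marginals are at most $\Theta$.
\end{lemma}
\begin{proof}
By \cite[Theorem 1.2]{BLS}, for a Borel cost with values in $[0,\infty]$, the optimal cost of transporting all but a mass $\eps$ increases to the dual value as $\eps\downarrow0$. Take the cost $0$ on $R$ and $\infty$ elsewhere. Suppose that $\phi(c)+\psi(c')\le0$ on $R$ and $\int(\phi+\psi)\dd\Theta>0$. Then $\{\phi>a,\ \psi>-a\}$ is positive for some $a$ and contains no pair in $R$. This is impossible, so the dual value is $0$.
\end{proof}

\begin{lemma}[Tangent directions]\label{le:tangent}
Let $\mu$ be a finite measure on $\LL$. There is a Borel family of closed cones $\CC(p)=-\CC(p)\subset\LL$ with the following properties.
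\begin{enumerate}[(a)]
\item Let $\Theta$ be a finite measure on a Polish space, $c\mapsto q(c)\in\LL$ a continuous map whose law is absolutely continuous with respect to $\mu$, and $K$ a compact set. For a.e.\ $c\in K$, every unit vector of $\CC(q(c))$ is a limit of normalized differences $q(c_n)-q(c)$ with $c_n\to c$ in $K$.
\item $\mu$ is concentrated on countably many compact sets $K$ such that, for $p_n\to p$ in $K$, all limits of normalized differences $p_n-p$ belong to $\CC(p)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $U$ range over a countable base of the unit sphere of $\LL$, closed under $U\mapsto-U$. Call a set $U$-free if none of its normalized differences lies in $U$. Let $N_U=N_{-U}$ be the essential union of the compact $U$-free sets. Let $\CC(p)$ be the cone over the complement of $\bigcup\{U:p\in N_U\}$.

If $C$ is compact, a.e.\ $p\in C\setminus N_U$ is approached within $C$ from directions in $U$. Otherwise $C\setminus N_U$ would contain a positive $U$-free set. Applying this to $C=q(K\cap\overline B)$, with $B$ in a countable base, gives (a). For (b), partition each $N_U$ into countably many $U$-free sets. By Lusin's theorem, nearly all of $\mu$ is carried by a compact set in which all these pieces are relatively open.
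\end{proof}

\section{Schedules and the gluing of partial solutions}\label{sec:glue}
A \emph{schedule} is a finite measure $m$ on labelled lines $(p,\tau)\in\LL\times[0,1]$. The label is the time until which the particle is allowed to stay on $p$. Let $\bar m$ be the marginal of $m$ on $\LL$, and $m_t$ that of its restriction to $\{\tau>t\}$. The schedule is \emph{feasible} if $m_t$ is monokinetic at time $t$ for a.e.\ $t$.

A \emph{clean flow} for $m$ is a flow $f=f^r+f^s$ issuing from $\bar m$, with $f^r_t\le m_t$ and $f^s$ thin. We call $m$ \emph{soluble} if every $m'\le m$ has a clean flow. By exhaustion, it suffices that every nonzero $m'\le m$ dominate a nonzero schedule with a clean flow. Hence sums, multiples and total variation limits of soluble schedules are soluble.

The following result is proved in Sections \ref{sec:trees} and \ref{sec:geometry}. Given a function $\tau$ on $\LL$, the \emph{size} of a pencil is $|p-q|+|t-\tau(p)|+|t-\tau(q)|$.

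\begin{theorem}[Cascades]\label{thm:cascade}
Let $\mu\ne0$ have compact support and overlap measure $\Lambda$, and let $\tau:\LL\to[0,1)$ be Borel. Suppose that for every positive set $B$ and every $\eps>0$, the pencils in $B\times B$ with $t>\tau(q)$ and size less than $\eps$ form a $\Lambda$-positive set. Then $(\mathrm{id},\tau)_\#\nu$ has a clean flow for some nonzero $\nu\le\mu$.
\end{theorem}

\begin{definition}
A \emph{plan} for $\mu$ consists of a soluble schedule $m_0$ (the \emph{singles}) and a measure $\kappa$ on triples $(p,q,\theta)$ (the \emph{pairs}), where $(p,q)$ is a pencil with time $t$ and $0<\theta<1$. We require that
\[
m:=m_0+\int\big((1-\theta)\delta_{(p,t)}+\theta\,\delta_{(q,t)}\big)\dd\kappa
\]
be feasible and that $\bar m\le\mu$.
\end{definition}

The schedule of a plan has a clean flow. Indeed, let the two particles of a pair leave the vertex along $\pi_{\theta\lambda}$ and $\pi_{1-(1-\theta)\lambda}$. This is an averaging of velocities for every $\lambda\in(0,1)$. By Lemma \ref{le:nikodym} we can choose $\lambda$ so that both outgoing rays lie in a fixed thin set.

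Our aim is a plan with $\bar m=\mu$. The next lemma says that, at a small cost to one population, a definite part of a second one can be either spared or hit before it overlaps with the first.

\begin{lemma}\label{le:shield}
Let $\alpha,\beta$ be feasible schedules with $\bar\alpha\perp\bar\beta$, and let $\eps,\gamma>0$. There is a Borel function $\tau'\le\tau$ of the labelled line such that $\alpha(\tau'<\tau)\le\eps$, the schedule $\alpha+\beta$ becomes feasible when $\tau$ is replaced by $\tau'$, and one of the following holds:
\begin{enumerate}[(i)]
\item $\beta(\tau'<\tau)\le\gamma$;
\item there is a measure $\kappa'$ of mass at least $\gamma/4$ on pairs $(a,b)$ of labelled lines that meet at a time $t\le\tau'(a)\wedge\tau'(b)$, with marginals $\kappa'_A\ll\alpha$ and $\kappa'_B\le\beta$.
\end{enumerate}
\end{lemma}
\begin{proof}
We may assume $\beta\neq0$. Setting $\tau'=0$ on sets of measure at most $\eps/2$ and $\gamma/2$, we reduce to compact sets $A,B$ with no line in common. Let $E\subset A\times B$ be the compact set of pairs that meet at a time $t\le\tau(a)\wedge\tau(b)$. Let $\Lambda$ be the restriction to $E$ of the overlap measure of $\alpha+\beta$, and put $M:=4|\beta|/\eps$.

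A measure $\kappa$ on $E$ with marginals at most $M\alpha$ and $\beta$ defines monotone right-continuous functions $t\mapsto x_t(b),y_t(a)\in[0,1]$: the marginals of its restriction to times in $[0,t]$ are $M(1-y_t)\alpha$ and $x_t\beta$. We claim that $\kappa$ can be chosen with
\begin{equation}\label{eq:xy}
y_t(a)\le x_t(b)\qquad\Lambda\text{-a.e.}
\end{equation}
Split $[0,1]$ into $n$ equal intervals. On each of them in turn, add a maximal measure, absolutely continuous with respect to $\Lambda$, allowed by the marginal bounds. At the end $s$ of the interval, a.e.\ pair that has met before $s$ satisfies $y_s(a)=0$ or $x_s(b)=1$, and hence $y_s(a)\le x_s(b)$. This linear inequality passes to a weak limit as $n\to\infty$, for all but countably many $s$. Letting $s\downarrow t$ gives \eqref{eq:xy}.

For $0\le\theta\le1/2$ put
\[
\tau_\theta(a):=\tau(a)\wedge\inf\{t:y_t(a)\le\theta\},\qquad \tau_\theta(b):=\tau(b)\wedge\inf\{t:x_t(b)>\theta\}.
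\]
By \eqref{eq:xy} and \eqref{eq:mono} these labels make $\alpha+\beta$ feasible. Also $\alpha(\tau_\theta<\tau)\le\alpha(y_1\le1/2)\le\eps/2$. If $\beta(x_1>0)\le\gamma/2$, then $\tau'=\tau_0$ gives (i).

Otherwise $\beta(x_1>\theta)>\gamma/2$ for small $\theta>0$. For $b$ in this set, the pairs with $t\le\tau_\theta(b)$ have conditional $\kappa$-mass $x_{\tau_\theta(b)}(b)\ge\theta$. Call $b$ good if a positive part of them also satisfies $t\le\tau_\theta(a)$. If the good $b$ have measure at least $\gamma/4$ for some $\theta$, we normalize these parts and obtain (ii) with $\tau'=\tau_\theta$.

In the remaining case, for each small $\theta$, take the pairs with $b$ not good and $t\le\tau_\theta(b)$, and divide their measure by $x_{\tau_\theta(b)}(b)$. We get a measure $\kappa^\theta$ of mass at least $\gamma/4$ with second marginal at most $\beta$. Its pairs have $t>\tau_\theta(a)$, and on such pairs the first marginal of $\kappa$ is at most $M\theta\alpha$. Thus $\kappa^\theta_A\le M\alpha$. Let $\kappa'$ be a weak limit as $\theta\downarrow0$. The marginal bounds and Lusin's theorem preserve the constraints $t\le\tau_0(a)$ and $t\le\tau_{\theta'}(b)$, for each fixed $\theta'>0$. Since $\tau_{\theta'}(b)\downarrow\tau_0(b)$, we obtain (ii) with $\tau'=\tau_0$.
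\end{proof}

In case (ii), give the line $b$ mass $1$ and the line $a$ mass $\eps/(1+\dd\kappa'_A/\dd\alpha)$, per unit of $\kappa'$. This produces pairs of total mass at least $\gamma/4$, which use at most $\eps\bar\alpha+\bar\beta$ and respect the labels $\tau'$.

\begin{proposition}\label{pr:nonzero}
Every nonzero $\mu$ has a nonzero plan.
\end{proposition}
\begin{proof}
We may assume that $\mu$ has compact support. For rational $s\in[0,1]$, call $B$ \emph{$s$-free} if $\Lambda$ vanishes on the pencils in $B\times B$ with $t<s$. Let $\tau(p)$ be the supremum of those $s$ for which $p$ lies in the essential union of the $s$-free sets.

Suppose that $\Lambda(t<\tau(p)\wedge\tau(q))>0$. Then there are disjoint $s$-free sets $A,B$ such that the pencils in $A\times B$ with $t<s$ form a positive set. Apply Lemma \ref{le:shield} to $\mu|_A\otimes\delta_s$ and $\mu|_B\otimes\delta_s$. For small $\eps,\gamma$ case (i) contradicts feasibility, so we obtain a nonzero plan made of pairs.

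Otherwise $(\mathrm{id},\tau)_\#\mu$ is feasible. If $\mu(\tau=1)>0$, free motion on this set gives a plan. If $\tau<1$ a.e., every positive set has a positive subset on which $(p,\tau(p))$ varies arbitrarily little. This subset is not $s$-free for $s$ slightly above the values of $\tau$ on it, and its pencils satisfy $t>\tau(p)\wedge\tau(q)$. So Theorem \ref{thm:cascade} applies to every nonzero $\mu'\le\mu$, and $(\mathrm{id},\tau)_\#\mu$ is soluble.
\end{proof}

\begin{proposition}\label{pr:full}
Every $\mu$ has a plan with $\bar m=\mu$.
\end{proposition}
\begin{proof}
Plans form a complete metric space for the total variation norm of $(m_0,\kappa)$. By Ekeland's principle there is a plan whose mass no other plan exceeds by more than half the distance between them. In particular,
\begin{equation}\label{eq:ekeland}
\text{no plan is obtained from it by removing a mass $a$ and adding a mass greater than $3a$.}
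\end{equation}
Let $\alpha$ be its schedule and write $\bar\alpha=g\mu$.

Suppose that $B=\{0<g<1-\gamma\}$ is positive for some $\gamma>0$. If $m_0$ charges the lines of $B$, we can add $\gamma m_0|_B$, against \eqref{eq:ekeland}. Otherwise, after decreasing $\gamma$ and possibly exchanging $p$ and $q$, there is a nonzero $\kappa'\le\kappa$ on which $p\in B$ and $\gamma\le\theta\le1-\gamma$. Remove $\eps\kappa'$, and add pairs on the same pencils with masses $\gamma^2$ on $p$ and $\eps\gamma$ on $q$, per unit of $\kappa'$. The result is a plan, and for small $\eps$ it contradicts \eqref{eq:ekeland}. Hence $g\in\{0,1\}$ a.e.

If $(1-g)\mu\ne0$, it has a nonzero plan, with schedule $\beta$. Fix $\gamma$ so small that any set of $\beta$-measure at most $\gamma$ meets singles and pairs of that plan of total mass at most $|\beta|/2$. Apply Lemma \ref{le:shield}. From the first plan remove the singles and pairs that have a member with $\tau'<\tau$, and a fraction $\eps$ of the rest. By absolute continuity, the mass removed tends to $0$ with $\eps$. In case (i) add the singles and pairs of the second plan whose labels are unchanged. In case (ii) add the pairs described after the lemma. We obtain a plan, and the mass added is at least $\min(|\beta|/2,\gamma/4)$. This again contradicts \eqref{eq:ekeland}.
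\end{proof}

\section{Collision trees and cascades}\label{sec:trees}
In this section and the next, $\mu$ and $\tau$ are as in Theorem \ref{thm:cascade}. We treat $\tau(p)$ as an additional coordinate of an initial line $p$.

\subsection*{Configurations and joins}
A \emph{history} describes finitely many particles of total mass one that merge two at a time. It is either a single line, or a pair $(T,\lambda)$ with $T$ a configuration and $0<\lambda<1$. A \emph{configuration} $T$ is a pair of histories whose final lines form a pencil $\pi$, with time in $(0,1)$ later than all their collisions. In the history $(T,\lambda)$ the two histories of $T$ have masses $1-\lambda$ and $\lambda$, and the final line is $\pi_\lambda$.

We write $z(T)$ and $P(T)$ for the vertex and the plane of $\pi$, and $\Sigma(T):=(z(T),P(T))$. Let $m^1_T,m^2_T$ be the initial mass distributions of the two histories. Letting both final lines continue freely gives a flow $F^T$ issuing from $m^1_T+m^2_T$. Its \emph{raw part} $R^T$ consists of the initial lines $p$, each up to the earliest of $\tau(p)$, its first collision and the time of $\pi$. Let $r^i(T)$ be the space-time mass of the raw part of the $i$-th history.

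Let $T,T'$ have pencils $\pi,\sigma$ with directions $u,u'$. A \emph{join} $T*T'$ is a configuration with histories $(T,\lambda)$ and $(T',\lambda')$. Thus
\begin{equation}\label{eq:join}
\pi_\lambda(t')=\sigma_{\lambda'}(t')
\end{equation}
at a time $t'$ later than both vertices. We call $\pi_\lambda,\sigma_{\lambda'}$ the \emph{join lines}. They are \emph{born} at $z(T)$ and $z(T')$. Let $w$ be the direction of the new pencil.

A \emph{seed system} of dimension $k\in\{1,2,3\}$ consists of a Borel set of configurations, the \emph{seeds}, and a nontrivial class $\mathcal S$ of finite measures on seeds, closed under sums and absolute continuity. The initial lines must have laws absolutely continuous with respect to $\mu$. Each seed is assigned a \emph{flat}, an affine subspace of $\R^4$ of dimension $k+1$ containing all its lines. If $k=3$ we require that the law of the vertex under any measure of $\mathcal S$ charge no hyperplane.

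A join is \emph{regular} if $T,T'$ have the same flat, which the join inherits, and in addition:
\begin{itemize}
\item if $k=2$, neither $u$ nor $u'$ is parallel to $w$;
\item if $k=3$, the vectors $u,u',w$ are independent, and whenever $T=T_1*T_2$,
\begin{equation}\label{eq:nd}
z(T')\notin\Span\big(P(T_i),z(T_{3-i})\big),\qquad i=1,2,
\end{equation}
and likewise with $T,T'$ exchanged. Spans of subsets of $\R^4$ are affine.
\end{itemize}
A \emph{tree} is a regular join of two seeds or of two trees. Its \emph{defect} is the space-time mass of the part of $F^T-R^T$ that lies inside its seeds, that is, before their vertices.

The derivatives of \eqref{eq:join} in $\lambda,\lambda',t'$ are nonzero multiples of $u,u',w$. So regular joins persist when $T,T'$ are perturbed within their flat. If $k\le2$, a regular join lies on a curve of regular joins of $T$ and $T'$, along which both $\lambda$ and $\lambda'$ are local coordinates. If $k=3$, then $z(T*T')=P(T)\cap P(T')$, so the join lines and $\Sigma(T*T')$ are smooth functions of $\Sigma(T),\Sigma(T')$.

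\subsection*{Approximation}
A measure $\Theta$ on seeds or trees is \emph{admissible} if the law of the seed in each position belongs to $\mathcal S$ and $\int(m^1_T+m^2_T)\dd\Theta\le C\mu$ for some $C$.

We say that $\tilde T$ is \emph{$\eps$-close} to $T$ if it is obtained by replacing the seeds of $T$ by seeds or trees with the same flat, in such a way that the pencils of the seeds and joins of $T$, their times, and the mass ratios of the joins move by at most $\eps$, and $r^i(\tilde T)\ge r^i(T)-\eps$. An admissible $\tilde\Theta$ is an \emph{$\eps$-approximation} of $\Theta$ if it is coupled, through $\eps$-close pairs, to some $\Theta'\le\Theta$ with $|\Theta'|\ge|\Theta|-\eps$, and
\begin{equation}\label{eq:usage}
\int m^i_T\dd\tilde\Theta\le\int m^i_T\dd\Theta+\eps\mu,\qquad i=1,2.
\end{equation}
Errors add when approximations are composed. A seed system is \emph{closed} if every admissible measure on seeds has, for every $\eps>0$, an $\eps$-approximation by trees of defect less than $\eps$.

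\begin{proposition}\label{pr:closed}
If there is a closed seed system, the conclusion of Theorem \ref{thm:cascade} holds.
\end{proposition}
We need two lemmas.

\begin{lemma}[Substitution]\label{le:subst}
Let $\Theta$ be an admissible measure on trees and $\eps>0$. There are $\eps'>0$ and finitely many admissible measures $\kappa_i$ on seeds with the following property. Inserting arbitrary $\eps'$-approximations of the $\kappa_i$ by trees in place of the seeds yields an $\eps$-approximation of $\Theta$.

If $k=3$, the result can be taken to be a finite sum of product measures, with one factor for each inserted tree. Each factor is a restriction of one of the chosen approximations, and each product is supported on an arbitrarily small compact set of trees of one shape.
\end{lemma}
\begin{proof}
Nearly all of $\Theta$ is carried by a compact set of trees of finitely many shapes. Partition it into small pieces, and let the $\kappa_i$ be the laws of the seeds on the pieces. If $k=3$, replace the measure on each piece by the product measure with the same seed laws and the same mass. Replace the seeds conditionally independently, and solve the equations \eqref{eq:join} again, from the earliest to the latest. On each piece, the mass with which a history of a seed enters the tree is constant up to a factor close to $1$. This gives \eqref{eq:usage} when $\eps'$ is small.

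Only the new instances of \eqref{eq:nd} remain, in which $T$ and $T'$ replace two sibling seeds. The span in \eqref{eq:nd} is a hyperplane determined by $T$. The point $z(T')$ is independent of $T$ and within $O(\eps')$ of a point whose law charges no hyperplane. By compactness, the mass where \eqref{eq:nd} fails tends to $0$ with $\eps'$. Nearly all of the remaining relatively open set is covered by finitely many disjoint small compact product sets.
\end{proof}

\begin{lemma}[Thinning]\label{le:thinning}
For a closed seed system there are an admissible measure $\kappa_0$ on seeds and $\eps_0>0$ with the following property. Let $\Theta$ be an $\eps_0/2$-approximation of $\kappa_0$ by trees and let $\eps>0$. There are an $\eps$-approximation $\tilde\Theta$ of $\Theta$ and an $\eps$-thin set $O$ such that, on a set of $\tilde\Theta$-measure at least $\eps_0/2$, every join line inherited from $\Theta$ lies in $O$ after its birth and up to time $1$.
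\end{lemma}
\begin{proof}
If $k\le2$, take any nonzero $\kappa_0$ and $\eps_0=|\kappa_0|/2$. Treat the joins from the earliest to the latest. At each join, Lemma \ref{le:nikodym} lets us move by an arbitrarily small amount along its curve of regular joins so that both join lines lie in a thin set. We then adjust the later joins. The resulting thin set is contained in an $\eps$-thin one.

Let now $k=3$.

\emph{Step 1: information at scale $\delta$.} For a bounded random vector $Y$, let $Y_\delta$ be the cube of the $\delta$-grid containing it. Put
\[
h(Y|X):=\frac{\log\PP(Y_\delta|X)}{\log\delta},
\]
where $\PP(Y_\delta|X)$ is the conditional probability of the observed cube. Write $a\gtrsim b$ if $(b-a)^+\to0$ in probability as $\delta\to0$. Then:
\begin{enumerate}[(H1)]
\item $0\le h(Y|X)\lesssim C$ and $h(Y|X)\gtrsim h(Y|X,X')$. The reverse of the last inequality also holds if $X'$ takes finitely many values.
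\item If, given $X$, the vector $Y'$ is a uniformly Lipschitz function of $Y$, then $h(Y|X)\gtrsim h(Y'|X)$.
\item If $X,X'$ are independent, then $h(Y)-h(Y|X)\lesssim h(Y|X')-h(Y|X,X')$.
\end{enumerate}
All three follow from Markov's inequality. Indeed, the mean of $1/\PP(Y_\delta|X)$ is at most the number of cubes, $\PP(Y_\delta|X,X')\le\PP(Y_\delta|X)/\PP(X'|X)$, and under the respective hypotheses
\[
\frac{\PP(Y_\delta|X)}{\PP(Y_\delta|X,X')},\qquad\frac1{\PP(Y'_\delta|Y_\delta,X)},\qquad\frac{\PP(Y_\delta|X)\,\PP(Y_\delta|X')}{\PP(Y_\delta)\,\PP(Y_\delta|X,X')}
\]
have bounded means. By (H1), replacing a measure by a fixed summand changes $h$ only by a term that tends to $0$ in probability.

For a random tree $W=T*T'$ put
\[
I(W):=\max\big\{h(\Sigma(W)|T),\,h(\Sigma(W)|T')\big\}.
\]
Suppose that $T=T_1*T_2$ is independent of $T'$. The plane $P(W)$ contains $z(T),z(W),z(T')$, and $P(T_i)$ together with $z(W)$ spans the hyperplane in \eqref{eq:nd}. So $P(W)$ is transversal to $P(T_i)$, and
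\[
z(T)=P(W)\cap P(T_i),\qquad P(T)=\Span\big(z(T_i),z(T),z(W)\big).
\]
Thus $\Sigma(T)$ is a smooth function of $\Sigma(W)$ and $\Sigma(T_i)$. On a small compact set of trees, (H1) and (H2) give
\begin{equation}\label{eq:monotone}
h(\Sigma(W)|T')\gtrsim h(\Sigma(W)|T',T_i)\gtrsim h(\Sigma(T)|T_i),\qquad i=1,2.
\end{equation}
In particular $I(W)\gtrsim I(T)$.

\emph{Step 2: a maximal level.} Let $c_0$ be the supremum of the numbers $c$ with this property: every admissible measure on seeds has, for every $\eps>0$, an $\eps$-approximation $\tilde\Theta$ by trees with $\limsup_{\delta\to0}\tilde\Theta(I\le c)<\eps$. By closedness and (H1), $0\le c_0<\infty$. Put $\eta=1/10$. There are then $\kappa_0$ and $\eps_0>0$ such that
\begin{equation}\label{eq:poor}
\limsup_{\delta\to0}\tilde\Theta(I\le c_0+\eta)\ge\eps_0\quad\text{for every $\eps_0$-approximation $\tilde\Theta$ of $\kappa_0$ by trees.}
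\end{equation}

Apply Lemma \ref{le:subst} to $\Theta$ three times, with small errors. The third time, insert trees for which $I>c_0-\eta$ outside an arbitrarily small mass, for all small $\delta$. Each original seed becomes a tree
\[
W=T*T',\qquad T=X_1*X_2,\quad T'=X_3*X_4,
\]
where the $X_i$ are trees. The new measure is a finite sum of product measures on small compact sets. Under each of them all the $X_i$, over all original seeds, are independent.

By \eqref{eq:monotone}, $I$ essentially increases along every branch towards the root. So $I(X_i)\gtrsim c_0-\eta$ for all $i$, outside a small mass. By \eqref{eq:poor}, along a sequence $\delta\to0$ and on a set of mass nearly $\eps_0$ or more, we also have $I(W)\lesssim c_0+\eta$ for all the $W$ simultaneously. On this set,
\[
h(\Sigma(W)|T',X_1)\gtrsim h(\Sigma(T)|X_1)\gtrsim I(X_2)\gtrsim c_0-\eta,\qquad h(\Sigma(W)|T')\lesssim c_0+\eta.
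\]
Now (H3) yields $h(\Sigma(W))-h(\Sigma(W)|X_1)\lesssim2\eta$, and the same holds for $X_2,X_3,X_4$.

Let $Y$ be the list of the cubes $\Sigma(W)_\delta$ for all original seeds. Using independence once more, we find, for arbitrarily small $\delta$, a set $\mathcal G$ of total mass at least $3\eps_0/4$ on which
\begin{equation}\label{eq:info}
\PP(Y|X_i)\le\delta^{-1/4}\,\PP(Y)\qquad\text{for all }i.
\end{equation}
Here $\PP$ is the relevant product measure, normalized.

\emph{Step 3: random selection.} For each such $\PP$, draw $N=\lceil\delta^{-1/2}\rceil$ independent samples $y_1,\dots,y_N$ of $Y$ and put
\[
\PP':=1_{\mathcal G^c}\PP+\frac1N\sum_{l=1}^N1_{\mathcal G}\,\PP(\,\cdot\,|Y=y_l).
\]
The law of $X_i$ under the $l$-th summand has density $\PP(\mathcal G,Y=y_l|X_i)/\PP(Y=y_l)$ with respect to its law under $\PP$. This density is at most $\delta^{-1/4}$ by \eqref{eq:info}, and its mean over $y_l$ is $\PP(\mathcal G|X_i)$. The average of the $N$ densities therefore has variance at most $\delta^{1/4}$. For some choice of the samples, the laws of each $X_i$ under $\PP'$ and $\PP$ differ by $O(\delta^{1/8})$ in total variation, and $\PP'(\mathcal G)=\PP(\mathcal G)+O(\delta^{1/8})$.

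Multiply $\PP'$ by $\prod_i\min(1,\dd\PP_{X_i}/\dd\PP'_{X_i})$. This removes a mass $O(\delta^{1/8})$ and makes the law of each $X_i$ at most the original one. Since the support of $\PP$ is small, we obtain an approximation of $\PP$, including \eqref{eq:usage}.

On $\mathcal G$ the variable $Y$ now takes at most $N$ values. The inherited join lines are Lipschitz functions of the $\Sigma(W)$, so they lie in $O(\delta^{-1/2})$ balls of radius $O(\delta)$ in $\LL$. For small $\delta$ their union over $0\le t\le1$ lies in an $\eps$-thin set.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:closed}]
Start from $\kappa_0$. At stage $n$, first approximate the current measure by one on trees of defect less than $2^{-n}$. Call their joins and seeds those of stage $n$. Then apply Lemma \ref{le:thinning}, obtaining a $2^{-n}$-thin set $O_n$ and an event $\mathcal A_n$. We may assume that finitely many shapes occur and that $\mathcal A_n$ is compact, with mass at least $\eps_0/3$. Choose the errors with sum less than $\eps_0/2$, and decreasing so fast that in all later trees and in the limit:
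\begin{enumerate}[(i)]
\item on $\mathcal A_n$, the join lines of stage $n$ lie in $O_n$ from a time $2^{-n}$ after their birth;
\item the part of $F^T-R^T$ inside the seeds of stage $n$ has mass less than $2^{1-n}$.
\end{enumerate}

The couplings define a Markov chain $(T_n)$ with killing. The event $\mathcal A$ that it is never killed and that infinitely many $\mathcal A_n$ occur has mass at least $\eps_0/3$. On $\mathcal A$ each join line converges, together with its mass and its lifetime. By (i), the interior of the limit segment lies in $\limsup O_n$. So the superposition $f^s$ of all these segments is thin. By (ii), it is the weak limit of $\int_{\mathcal A}(F^{T_n}-R^{T_n})$.

The flows $\int_{\mathcal A}F^{T_n}$ issue from measures $\nu_n\le C\mu$, by \eqref{eq:usage}, and their raw parts at time $t$ are at most $\nu_n|_{\{\tau>t\}}$. Along a subsequence the densities with respect to $\mu$ and $\dd t\otimes\mu$ converge weakly$^*$. The limit is a clean flow for $(\mathrm{id},\tau)_\#\nu$, with $0\ne\nu\le C\mu$. It remains to divide by $C$.
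\end{proof}

\section{The geometry of small overlaps}\label{sec:geometry}
In view of Proposition \ref{pr:closed}, Theorem \ref{thm:cascade} follows from the next result.

\begin{proposition}\label{pr:geometry}
Under the hypotheses of Theorem \ref{thm:cascade} there is a closed seed system.
\end{proposition}

If $\mu$ charges the set of lines contained in some hyperplane, we restrict it to that set. The alternative $k=3$ then cannot occur below. Otherwise vertices charge no hyperplane, since given $p$ the time has an absolutely continuous law. Let $\Xi(p)$ be the linear span of the cone $\CC(p)$ of Lemma \ref{le:tangent}. For $u\in\R^3$ put $\LL_u:=\R u\times\R u\subset\LL$.

\subsection*{Classes of edges}
A \emph{class} consists of a positive set $A$ and decreasing Borel sets $E_n\subset A\times A$ of pencils with $t>\tau(q)$ and size less than $1/n$, such that $\Lambda(E_n\cap(B\times B))>0$ for all $n$ and all positive $B\subset A$. By hypothesis a class exists. The elements of $E_1$ are the \emph{edges}, with \emph{tail} $p$ and \emph{head} $q$. Almost every line of $B$ is the tail of a conditionally positive set of edges in $E_n\cap(B\times B)$, since the exceptional lines span no edge. The same holds for heads.

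We pass to subclasses by shrinking $A$ and the $E_n$. If the edges are divided into two Borel sets, one of them yields a subclass. Indeed, if the first fails for some $n$ on a positive set $B$, the second works on $B$. \emph{We may therefore assume that any given Borel property holds either for all edges or for none}, and we do so for each property that arises. We make the following normalizations.

\begin{enumerate}[(a)]
\item Either $t>\tau(p)$ for all edges (the \emph{two-sided} case) or $t<\tau(p)$ for all edges (the \emph{one-sided} case).
\item There is a Borel unit vector $L$ on $A$ such that, on $E_n$, $w/|w|$ is within $1/n$ of both $L(p)$ and $L(q)$. To obtain it, divide the edges according to finer and finer partitions of the sphere, exhausting $A$ at each step. We treat $L$ as a further coordinate. Since $q-p=(-tw,w)$, Lemma \ref{le:tangent}(b) gives
\begin{equation}\label{eq:L}
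(-\tau(p)L(p),L(p))\in\CC(p)\quad\text{a.e.\ in }A.
\end{equation}
\item Let $V^t(p)$ be the intersection over $n$ of the essential spans of the directions of the edges in $E_n$ with tail $p$. Define $V^h(q)$ in the same way for heads. We choose a subclass on which their dimensions are constant with minimal sum, so that they do not change in further subclasses. We may assume that $w\in V^t(p)\cap V^h(q)$ for all edges and that $V^t+V^h$ has constant dimension.
\end{enumerate}
A function of the edge is \emph{atomic} if its value is an atom of its conditional law given the tail, and \emph{diffuse} otherwise. Up to null sets, both properties are inherited by subclasses.

Let $e=(p,q)$ be an edge. A \emph{child of order $n$ at $q$} is an edge of $E_n$ earlier than $e$ and having $q$ as its tail or head. We write it as a pencil $\sigma=(q,q')$, with direction $u'$. By (b), $u'/|u'|$ is close to $L(q)$ if $q$ is the tail, and to $-L(q)$ if $q$ is the head. Both types exist for all $n$.

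A child $\pi=(p,p')$ at $p$, with direction $u$, is defined in the same way in the two-sided case. In the one-sided case it is an edge with tail $p$ and time in $(t-1/n,t)$. Since the time is diffuse, a.e.\ edge has such children, and they can be required to share with $e$ the values of finitely many atomic functions.

Unless stated otherwise, children are drawn from the conditional measures of $\Lambda$, restricted to a positive set depending on $e$. Their laws are then absolutely continuous with respect to $\Lambda$.

\subsection*{Two ways of producing joins}
Except in part of Case 1 below, the seeds are the edges, in either order, and $\mathcal S$ consists of the measures absolutely continuous with respect to $\Lambda$. When $w\nparallel L(q)$ we put $H:=\Span(w,L(q))$.

\begin{lemma}\label{le:criteria}
The seed system is closed if nearly all of every measure on edges in $\mathcal S$ can be supplied with children of arbitrarily high order, with laws in $\mathcal S$, satisfying \emph{(P)} when $k\le2$, and \emph{(J1)} or \emph{(J2)} when $k=3$:
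\begin{enumerate}
\item[(P)] Both children have the same flat as $e$. If $k=2$, then $u,u'$ lie strictly on the same side of $\R w$.
\item[(J1)] The vectors $u,u',w$ are independent, and $u,u'$ lie strictly on the same side of a plane $\Span(w,\xi(t))$ with $\xi\in\CC(p)\cup\CC(q)$.
\item[(J2)] We have $w\nparallel L(q)$, $u\notin H$, and $\xi(t)\notin H$ for some $\xi\in\CC(p)\cup\CC(q)$.
\end{enumerate}
\end{lemma}
\begin{proof}
It suffices to produce regular joins near $e$ with arbitrarily small $\lambda,\lambda'>0$, whose two main initial lines have laws at most those of $p$ and $q$. Indeed, after removing a small mass, the laws of $p',q'$ have bounded densities, and \eqref{eq:usage} follows. The loss in $r^i$ and the defect are $O(1/n+\lambda+\lambda')$.

Under (P), the equation $\alpha u-\beta u'\in\R w$ has arbitrarily small positive solutions, and these give the required joins of $\pi$ and $\sigma$.

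For $k=3$, consider the data $c=(e,\pi,\sigma)$. We join $\pi$ to the child $\tilde\sigma$ of nearby data $\tilde c$. By Lemma \ref{le:match}, it suffices to find one suitable pair $(c,\tilde c)$ in each positive compact set $K$. We may assume that $K$ is the support of the measure restricted to it. Equation \eqref{eq:join} reads $p(t')+\alpha u=\tilde q(t')+\beta\tilde u'$, where $\alpha,\beta$ are positive multiples of $\lambda,\lambda'$. It is equivalent to each of
\begin{equation}\label{eq:offset}
\alpha u-\beta\tilde u'-(t'-t)w=(\tilde q-q)(t'),\qquad
\alpha u-\beta\tilde u'-(t'-\tilde t)\tilde w=(\tilde p-p)(t').
\end{equation}
By Lemma \ref{le:tangent}(a), for a.e.\ $c$ we can let $\tilde c\to c$ with $\tilde q-q$, or $\tilde p-p$, asymptotically directed along either of $\pm\xi$. Under (J1) we have $\xi(t)=\alpha_0u-\beta_0u'+\gamma_0w$ with $\alpha_0\beta_0>0$. One choice of sign gives $\alpha,\beta>0$.

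Under (J2), include in $c$ two children $\sigma_\pm$ at $q$. Take their directions $u'_\pm$ so close to the rays of $\pm L(q)$ that the two determinants $\det(u,u'_\pm,w)$ have opposite signs, and the $u$-coordinates of $\xi(t)$ in the two bases $(u,u'_\pm,w)$ have the same sign. As before, there are $\tilde c$ arbitrarily close to $c$ for which both solutions $\alpha_\pm$ are positive. They form a relatively open subset of $K$, hence a positive one. Moreover
\[
-\beta_\pm\det(u,\tilde u'_\pm,v_{\tilde q}-v_p)=\det(u,x_{\tilde q}-x_p,v_{\tilde q}-v_p)=:\phi(\tilde q).
\]
The derivative of $\phi$ at $q$ in the direction \eqref{eq:L} is $(t-\tau(q))\det(u,L(q),w)\ne0$. By Lemma \ref{le:tangent}(a), the $\tilde c$ near $c$ with $\phi(\tilde q)=0$ form a null set. For the others, one of $\beta_\pm$ is positive.
\end{proof}

\begin{lemma}[Sliding]\label{le:slide}
Consider a measure on data that include an edge $e$ with time $t$ and a child $\sigma=(q,q')$ at either endpoint $q$ of $e$. Suppose that the plane of $\sigma$ is an atom of its conditional law given $q'$. Then nearly all the data can be matched, with both marginals at most the given measure, to arbitrarily close data whose child $\tilde\sigma=(\tilde q,q')$ has the same plane as $\sigma$ and satisfies
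\[
\tilde\sigma_\lambda(t)=q(t),\qquad\tilde\sigma_\lambda\ne q,\qquad\text{with $\lambda>0$ arbitrarily small.}
\]
The value of any further function of $\sigma$ that is an atom given $q'$ can be preserved as well.
\end{lemma}
\begin{proof}
We use Lemma \ref{le:match}. In a small positive compact set, condition on $q'$, the plane and the further value. The lines of the plane are affine functions of time. Choose the coordinate so that $q'\equiv0$ and the lines $q$ have positive slope. The time at which $q$ meets $q'$ has no atoms, and given $q$ the time $t$ has no atoms.

Let $\psi$ be the upper envelope of the lines in the support of the law of $q$. It is convex, so only countably many lines touch it at more than one time. Hence $q(t)<\psi(t)$ almost surely. A positive set of $\tilde q$ then has $\tilde q(t)>q(t)$, and almost all of these meet $q'$ at a different time from $q$. Take $\lambda=1-q(t)/\tilde q(t)$.
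\end{proof}

\subsection*{Proof of Proposition \ref{pr:geometry}}
We distinguish four cases. For joins obtained by sliding with small $\lambda$ and children of high order, the conditions in the definition of closedness follow as at the start of the proof of Lemma \ref{le:criteria}.

\medskip\noindent\textbf{Case 1: one-sided, $\R w$ atomic.}
Put $V:=V^h$. At $q$ we use only children whose head is $q$. Lemma \ref{le:slide} applies to them.

If $\dim V=1$, take $k=1$, with the plane of the edge as its flat. A child at $p$ with $u\parallel w$ and any child at $q$ satisfy (P).

Let $\dim V\ge2$. Slide a child with $u'\nparallel w$, and replace $q$ by the history $(\tilde\sigma,\lambda)$. We call the resulting configuration $G$ a \emph{modified edge}. It approximates $e$. Its direction is $w_G=w+bu'$ with $b\ne0$, and we put $H_G:=\Span(w,u')\subset V(q)$.

Suppose that $\dim V=2$ and $V(q)$ is atomic. Take $k=2$, with flat $q+V(q)$, and preserve the value of $V$ when sliding. Choose a child $\pi$ at $p$ with $u\parallel w$ and the same flat. Equation \eqref{eq:join} for $\pi,\tilde\sigma$ has the solution $(0,\lambda,t)$, and neither $u$ nor $u'$ is parallel to $w_G$. Moving along the curve of solutions makes the first ratio positive and gives the required regular join.

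Suppose finally that $\dim V=3$, or that $\dim V=2$ and $V(q)$ is diffuse. Take $k=3$. The seeds are now the edges and the modified edges. For the latter, $\mathcal S$ consists of the measures under which $e$ and $\tilde\sigma$ have laws absolutely continuous with respect to $\Lambda$. We have $V(p)\not\subset H_G$ almost everywhere.

We claim that some $\xi\in\CC(p)$ has $\xi(t)\notin H_G$. Let $K$ be as in Lemma \ref{le:tangent}(b). Almost every edge with head $p\in K$ and direction $u^*$ is a limit of edges with the same tail, the same plane, and other heads in $K$. Hence $\CC(p)\cap\LL_{u^*}\ne\{0\}$. Fix finitely many such vectors $\xi$ whose directions $u^*$ span $V(p)$. For all but finitely many $t$ the vectors $\xi(t)$ span $V(p)$, which proves the claim.

Given $G$, choose a child $(p,q_1)$ of $e$ with direction parallel to $w$. Almost surely $V(q_1)\not\subset H_G$. Modify this child by sliding a child at $q_1$ whose direction is outside $H_G$. We get a modified edge $G_1$ with tail $p$ and direction $u\notin H_G$. Equation \eqref{eq:join} for $G_1$ and $\tilde\sigma$ has the solution $(0,\lambda,t)$, with independent $u,u',w_G$.

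Now take $\tilde\sigma$ from nearby data, whose tail $\tilde p$ differs from $p$ in a direction close to $\pm\xi$. As in the second equation of \eqref{eq:offset}, one sign makes the first ratio positive, while the second stays close to $\lambda>0$. By Lemma \ref{le:match}, measures on modified edges are approximated by joins $G_1*\tilde\sigma$ with arbitrarily small first ratio.

The first history of such a join has small defect. So has the second if $\lambda$ is small and $\tilde\sigma$ has high order. Thus measures on edges have approximations by trees of small defect. For a general modified edge, one further substitution (Lemma \ref{le:subst}) inserts such a tree in place of $\tilde\sigma$. The system is closed.

\medskip\noindent\textbf{Case 2: one-sided, $\R w$ diffuse, $w\parallel L(q)$.}
All edges with a given head have the same plane. So Lemma \ref{le:slide} applies to children with tail $p$ or tail $q$. Moreover $\dim V^t\ge2$. Choose a child at $p$. It has $u\nparallel w$ almost surely.

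If $\dim V^t=2$ and $V^t(p)=V^t(q)$, take $k=2$, with flat $p+V^t(p)$, and a child with tail $q$ and $u'\nparallel w$. Otherwise $V^t(q)\not\subset\Span(u,w)$. Then take $k=3$ and a child with tail $q$ such that $u,u',w$ are independent. In both cases slide the two children. The two new lines pass through the vertex of $e$, so they form a regular join near $e$.

\medskip\noindent\textbf{Case 3: two-sided, $w\parallel L(p)$ and $w\parallel L(q)$.}
All edges through a given line have the same plane. Take it as the flat, with $k=1$. Then (P) holds.

\medskip\noindent\textbf{Case 4: $w\nparallel L(q)$, and either two-sided or $\R w$ diffuse.}
This covers all remaining possibilities, after reversing the edges in the two-sided case if necessary. Here $H\subset V^h(q)$, and there are children at $p$ with $u\nparallel w$. Since $u'$ can be taken close to either ray of $\pm L(q)$, condition (P) holds with $k=2$ and flat $p+H$ whenever all children share the plane $H$ of $e$.

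\smallskip\emph{4a. Some $\xi\in\CC(p)\cup\CC(q)$ has $\xi(t)\notin H$.}
In the two-sided case, if $V^t(p)+V^h(p)\not\subset H$, then (J2) holds. Otherwise $V^t+V^h$ has dimension two and equals $H$ at both endpoints, so (P) holds.

Consider the one-sided case. Given $p$, only countably many planes contain the direction with positive conditional probability. So if $H$ is diffuse, then $u\notin H$ almost surely, and (J2) holds.

Let $H$ be atomic. Every positive set of edges contains an edge $e$ and an earlier edge with the same tail, the same $H$, and direction $u\nparallel w$. Give this pair the sign $+$ if $u$ and $L(q)$ lie on the same side of $\R w$ in $H$, and the sign $-$ otherwise. Divide the edges into the essential union of the compact sets with no pair of sign $+$ and its complement. After passing to a subclass, there is one sign such that every positive set contains a pair of that sign. Lemma \ref{le:match} then provides children at $p$ of this sign and of arbitrarily high order.

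At $q$ use children with tail $q$ if the sign is $+$, and with head $q$ otherwise. Let $V(q)$ denote $V^t(q)$ or $V^h(q)$ accordingly. Modulo $w$, the direction $u'$ is arbitrarily close to the ray of $u$. If $V(q)\not\subset H$, we can take $u'\notin H$, and (J1) holds with the given $\xi$.

If $V(q)\subset H$, the child $\sigma$ has the same $H$ as $e$, and (P) holds. Indeed, if $q$ is the head of $\sigma$, the plane $H$ of $\sigma$ lies in $V^h(q)$. If $q$ is its tail, that plane is an atom spanned by directions of edges with tail $q$, so it lies in $V^t(q)$.

\smallskip\emph{4b. $\xi(t)\in H$ for all $\xi\in\Xi(p)+\Xi(q)$.}
We first show that $\Xi(q)\not\subset\LL_{L(q)}$ for a.e.\ edge. Otherwise there are a line $p$, a compact set $J$ of positive length, and a continuous family of edges $(p,q_t)$, $t\in J$, with time $t$ and $\Xi(q_t)\subset\LL_{L(q_t)}$. We may assume that the $q_t$ lie in one set $K$ of Lemma \ref{le:tangent}(b), and that $L(q_t)\cdot L_0>1/2$ for a fixed unit vector $L_0$.

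As $t'\to t$, the difference $q_{t'}-q_t$ is asymptotically in $\LL_{L(q_t)}$. Its value at time $t$ is $(t-t')w_{t'}$, which is transversal to $L(q_t)$. So $|t'-t|=o(|q_{t'}-q_t|)$. It follows that $\psi(t):=v_{q_t}\cdot L_0$ satisfies
\[
|t'-t|=o\big(|\psi(t')-\psi(t)|\big)\qquad\text{as }t'\to t\text{ in }J.
\]
On a compact subset of $J$ of positive length, $\psi$ is then injective and its inverse has derivative zero everywhere. The range of such a function is null, a contradiction.

Almost every line of $A$ is a head, so we can choose $\xi_p\in\Xi(p)\setminus\LL_{L(p)}$. By \eqref{eq:L}, a.e.\ edge satisfies
\begin{equation}\label{eq:H}
H=\Span(L(p),\xi_p(t))=\Span(L(q),\xi_q(t)).
\end{equation}
Put $D(p):=\det(L(p),x_{\xi_p},v_{\xi_p})$. If $D=0$ on $A$, the planes in \eqref{eq:H} do not depend on $t$. All children then share $H$, and (P) holds.

Otherwise we may assume that $D$ has constant sign, and that $L(p)$ and $\xi_p$ are nearly constant on $A$. The normals $N_p:=L(p)\times\xi_p(t)$ and $N_q:=L(q)\times\xi_q(t)$ to $H$ are then positive multiples of each other. By \eqref{eq:H}, a child at $p$ with time $s<t$ has direction $u=aL(p)+b\,\xi_p(s)$, so
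\[
N_p\cdot u=b\,(s-t)D(p).
\]
The same formula holds at $q$. We may assume that the sign of $b$ depends only on whether the line is the tail or the head of the child. In the two-sided case $b\ne0$ at heads, since $w\nparallel L(q)$. In the one-sided case $b\ne0$ at tails, since $\R w$ is diffuse.

Use children of this type at both $p$ and $q$. Then $u,u'$ lie strictly on the same side of $H$. Taking $u'$ close enough to $\R L(q)$ makes $u,u',w$ independent. Thus (J1) holds with the vector \eqref{eq:L} at $q$, and we take $k=3$. \qed

\section{The solution in Eulerian coordinates}\label{sec:end}
\begin{proof}[\textbf{Proof of Theorem \ref{thm:flow}}]
By Proposition \ref{pr:full} there is a plan whose schedule $m$ satisfies $\bar m=\mu$. Let $f=f^r+f^s$ be a clean flow for $m$. Then $f^r_t\le m_t\le\mu$. Choose a finite measure $\nu$ with $f_t\dd t\ll\dd t\otimes\nu$, and let $\Lambda$ be its overlap measure. By Lemma \ref{le:thin}, for $\Lambda$-a.e.\ pencil the density of $f^s_t$ vanishes at both lines. Since $m$ is feasible, the density of $f^r_t$ vanishes at one of them at least. By \eqref{eq:mono}, $f_t$ is monokinetic at time $t$ for a.e.\ $t$.
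\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:main}}]
Let $d=3$ and apply Theorem \ref{thm:flow} to $\mu=(\mathrm{id},v_0)_\#\rho_0$. For a.e.\ $t_1\in(1/2,1)$, inequality \eqref{eq:flow} holds on $[0,t_1]$ with the terminal term given by $f_{t_1}$, and the energy of $f_{t_1}$ is at most that at a.e.\ earlier time. Restart from $f_{t_1}$ at such a time, and repeat. This gives a flow on $(0,\infty)$ that is monokinetic at a.e.\ time.

The image of $f_t\dd t$ under $(t,p)\mapsto(t,p(t),v_p)$ is then concentrated on the graph of a Borel field $v$. Let $\rho_t$ be the law of $p(t)$ under $f_t$. Properties (a) and (b) are now the defining properties of a flow. The continuity equation provides a narrowly continuous representative of $\rho$ \cite[Lemma 8.1.2]{AGS}.

If $d<3$, regard the data as living on $\R^d\times\{0\}\subset\R^3$. The entropies $S(v)=|v_j|$ with $j>d$ show that these components of $v$ vanish. By the continuity equation, the mass remains on $\R^d\times\{0\}$.
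\end{proof}

\begin{thebibliography}{99}
\bibitem{A} G.~Alberti, \emph{Rank one property for derivatives of functions with bounded variation}, Proc. Roy. Soc. Edinburgh Sect. A 123 (1993).
\bibitem{AM} G.~Alberti and A.~Marchese, \emph{On the differentiability of Lipschitz functions with respect to measures in the Euclidean space}, Geom. Funct. Anal. 26 (2016).
\bibitem{AGS} L.~Ambrosio, N.~Gigli and G.~Savar\'e, \emph{Gradient flows in metric spaces and in the space of probability measures}, 2nd ed., Birkh\"auser, 2008.
\bibitem{BLS} M.~Beiglb\"ock, C.~L\'eonard and W.~Schachermayer, \emph{A general duality theorem for the Monge--Kantorovich transport problem}, Studia Math. 209 (2012); arXiv:0911.4347.
\bibitem{BD} S.~Bianchini and S.~Daneri, \emph{On the sticky particle solutions to the multi-dimensional pressureless Euler equations}, arXiv:2004.06557.
\bibitem{Bo} F.~Bouchut, \emph{On zero pressure gas dynamics}, in Advances in kinetic theory and computing, World Scientific, 1994.
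\bibitem{BG} Y.~Brenier and E.~Grenier, \emph{Sticky particles and scalar conservation laws}, SIAM J. Numer. Anal. 35 (1998).
\bibitem{BCH} A.~Bressan, G.~Chen and S.~Huang, \emph{Generic singularities for 2D pressureless flow}, arXiv:2307.11602.
\bibitem{BN} A.~Bressan and T.~Nguyen, \emph{Non-existence and non-uniqueness for multidimensional sticky particle systems}, Kinet. Relat. Models 7 (2014).
\bibitem{CHT} G.~Cao, F.~Huang and G.~Tang, \emph{Radial pressureless Euler flow: structure and stability of absorption at the origin}, arXiv:2610.16436.
\bibitem{CFGS} J.~A.~Carrillo, E.~Feireisl, P.~Gwiazda and A.~\'Swierczewska-Gwiazda, \emph{Weak solutions for Euler systems with non-local interactions}, J. Lond. Math. Soc. 95 (2017).
\bibitem{CSW} F.~Cavalletti, M.~Sedjro and M.~Westdickenberg, \emph{A variational time discretization for compressible Euler equations}, Trans. Amer. Math. Soc. 371 (2019).
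\bibitem{CCHK} A.~Chang, M.~Cs\"ornyei, K.~H\'era and T.~Keleti, \emph{Small unions of affine subspaces and skeletons via Baire category}, Adv. Math. 328 (2018).
\bibitem{ERS} W.~E, Yu.~G.~Rykov and Ya.~G.~Sinai, \emph{Generalized variational principles, global weak solutions and behavior with random initial data for systems of conservation laws arising in adhesion particle dynamics}, Comm. Math. Phys. 177 (1996).
\bibitem{E} I.~Ekeland, \emph{On the variational principle}, J. Math. Anal. Appl. 47 (1974).
\bibitem{F} K.~J.~Falconer, \emph{Sets with prescribed projections and Nikodym sets}, Proc. London Math. Soc. 53 (1986).
\bibitem{G} E.~Grenier, \emph{Existence globale pour le syst\`eme des gaz sans pression}, C. R. Acad. Sci. Paris 321 (1995).
\bibitem{GRSW} P.~Gwiazda, D.~N.~Reynolds, A.~\'Swierczewska-Gwiazda and J.~Wo\'znicki, \emph{Weak-strong stability and uniqueness of measure-valued solutions to (nonlocal) pressureless Euler-type systems}, arXiv:2611.34227.
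\bibitem{HV} T.~S.~Han and S.~Verd\'u, \emph{Approximation theory of output statistics}, IEEE Trans. Inform. Theory 39 (1993).
\bibitem{H} M.~Hochman, \emph{On self-similar sets with overlaps and inverse theorems for entropy}, Ann. of Math. 180 (2014).
\bibitem{HW} F.~Huang and Z.~Wang, \emph{Well posedness for pressureless flow}, Comm. Math. Phys. 222 (2001).
\bibitem{HK} R.~Hynd and H.~K.~Kim, \emph{Uniqueness of pressureless flow}, arXiv:2610.11927.
\bibitem{K} H.~G.~Kellerer, \emph{Duality theorems for marginal problems}, Z. Wahrsch. Verw. Gebiete 67 (1984).
\bibitem{NS} L.~Natile and G.~Savar\'e, \emph{A Wasserstein approach to the one-dimensional sticky particle system}, SIAM J. Math. Anal. 41 (2009); arXiv:0902.4373.
\bibitem{S} M.~Sever, \emph{An existence theorem in the large for zero-pressure gas dynamics}, Differential Integral Equations 14 (2001).
\bibitem{W} A.~D.~Wyner, \emph{The common information of two dependent random variables}, IEEE Trans. Inform. Theory 21 (1975).
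\bibitem{Z} Ya.~B.~Zeldovich, \emph{Gravitational instability: an approximate theory for large density perturbations}, Astron. Astrophys. 5 (1970).
\end{thebibliography}
\end{document}
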